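\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ai}{\operatorname{Ai}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{The Boundary Magnetization of Conformal Loop Ensembles}
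\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $4<\kappa<8$, every CLE$(\kappa)$ loop that touches the unit circle carries the covariant boundary measure of Alberts and Sheffield. Giving the loops independent two-valued spins and adding up these measures produces the continuum boundary magnetization of the critical Potts and divide-and-color models. We compute the law of the total magnetization for $\kappa>16/3$. For every $\kappa\in(4,8)$ we compute all of its correlation functions, and all of its susceptibilities of order greater than $\kappa/(2\kappa-8)$. The law and the susceptibilities are expressed through the equation $\psi''=x^{m-2}(x+E)\psi$, where $m=4/(\kappa-4)$. For percolation we obtain the density of the magnetization and the size distribution of the boundary clusters in closed form.
\end{abstract}

\section{Introduction}

\subsection{Statement of Main Result}

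Consider a non-nested CLE$(\kappa)$ in the unit disk, with $4<\kappa<8$. Infinitely many of its loops touch the unit circle, each in a set of dimension $d=2-8/\kappa$. For a single chordal SLE curve, Alberts and Sheffield \cite{AS} constructed a conformally covariant measure on such a set, and Lawler \cite{Law} showed that it is a constant multiple of the Minkowski content (see also \cite{Zhan}). Every loop $\ell$ therefore carries a measure $\mu_\ell$ on the circle. We normalize it as in \cite{AS} and call its total mass $X_\ell$.

The ensemble is meant to describe the critical random cluster model with free boundary conditions and cluster weight $Q=4\cos^2(4\pi/\kappa)$, and $X_\ell$ plays the role of the number of boundary sites in a cluster. These measures are what is needed to couple the model to a magnetic field on the boundary. The purpose of this paper is to solve the resulting model.

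Fix $\lambda_+>0>\lambda_-$, and give the loops independent spins $y_\ell\in\{\lambda_+,\lambda_-\}$ with mean zero. The \textbf{boundary magnetization} is
\[
\mathcal M:=\lim_{\delta\downarrow0}\sum_{\ell:\,X_\ell>\delta}y_\ell X_\ell .
\]
When $\PP(y_\ell=\lambda_+)=1/Q$ this is the Edwards--Sokal description of the $Q$-state Potts model, and $\EE[e^{t\mathcal M}]$ is its partition function in a boundary field $t$. Other probabilities give the divide-and-color models \cite{Hag,MSW}. It will turn out that $\EE\sum X_\ell^2$ is finite only for $\kappa>16/3$. The following objects make sense for every $\kappa$.

\begin{definition}
The $n$-point \textbf{correlation measure}, on $n$-tuples of distinct boundary points, is
\[
\mathcal C_n(dx):=\EE\sum_{\ell_1,\dots,\ell_n}\EE[y_{\ell_1}\cdots y_{\ell_n}\mid\text{loops}]\,\mu_{\ell_1}(dx_1)\cdots\mu_{\ell_n}(dx_n).
\]
We will see that it has a density $C_n$. The \textbf{truncated} function is $C_n^T:=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\prod_{A\in\pi}C_{|A|}(x_A)$, summed over the partitions of $\{1,\dots,n\}$. Its integral is the $n$th \textbf{susceptibility}.
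\end{definition}

To state the result, put
\[
g=\frac4\kappa,\qquad q=e^{i\pi g},\qquad m=\frac4{\kappa-4},\qquad
\sigma=\Big(\frac2d\Big)^{d}\,\frac{\Gamma(1-g)\Gamma(2g)}{\Gamma(3g-1)} .
\]
Percolation, the Ising model and the three-state Potts model correspond to $m=2,3,5$. For $E\in\C$ let $\psi_E$ be the solution on $(0,\infty)$ of
\begin{equation}\label{ODE}
\psi''(x)=x^{m-2}(x+E)\,\psi(x)
\end{equation}
that satisfies
\[
\psi_E(x)\sim x^{(1-m)/4}\exp\Big(-\sum_{k\ge0}\binom{1/2}{k}E^k\,\frac{x^{1/d-k}}{1/d-k}\Big),\qquad x\to\infty,
\]
where $x^0/0$ is read as $\log x$. Since $m>1$, the values $\psi_E(0)$ and $\psi_E'(0)$ exist. They are entire functions of $E$. With $E_\pm:=\sigma(\lambda_+q^{\pm1}+\lambda_-q^{\mp1})$, define the entire function
\begin{equation}\label{Zdef}
Z(\lambda_+,\lambda_-):=\frac{E_-\,\psi_{E_+}(0)\,\psi'_{E_-}(0)-E_+\,\psi_{E_-}(0)\,\psi'_{E_+}(0)}{(E_--E_+)\,\psi_0(0)\,\psi_0'(0)} .
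\end{equation}

\begin{theorem}\label{main}
Let $4<\kappa<8$ and $\lambda_+>0>\lambda_-$.
\begin{enumerate}
\item Each $\mathcal C_n$ has a density, given by the absolutely convergent integrals \eqref{CF}.
\item If $\kappa>16/3$, then $\mathcal M$ exists almost surely and
\[
\EE[e^{t\mathcal M}]=Z(t\lambda_+,t\lambda_-)\qquad\text{for all }t\in\C .
\]
\item For every $\kappa\in(4,8)$ and every integer $n>1/d$, the function $C_n^T$ is integrable and
\[
\int_{[0,2\pi]^n}C_n^T(\theta)\,d\theta=\frac{d^n}{dt^n}\Big|_{t=0}\log Z(t\lambda_+,t\lambda_-).
\]
\end{enumerate}
\end{theorem}

For the three-state Potts value $\kappa=24/5$, part three gives every susceptibility of order $n\ge4$ in terms of $\psi''=x^3(x+E)\psi$. For percolation \eqref{ODE} is Airy's equation, and the laws can be written down.

\begin{corollary}\label{perc}
Let $\kappa=6$, so that $\sigma=3^{-1/3}\Gamma(1/3)^2$.
\begin{enumerate}
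\item If the spins are $\pm1$, then $\mathcal M/(2^{2/3}3^{1/2}\sigma)$ has density $-\sqrt3\,\Ai'(x^2)$ on $\R$.
\item The expected number of loops with $X_\ell/\sigma\in dt$ is
\[
\frac{3\sqrt3}{4\sqrt\pi}\;t^{-5/2}\Big(1+\frac{t^3}2\Big)e^{-t^3/12}\,dt,\qquad t>0 .
\]
\end{enumerate}
\end{corollary}

The strong field limit gives the boundary free energy, and also the constant in front of it.

\begin{corollary}\label{strong}
Suppose $1/d$ is not an integer, and let $\phi=\arg E_+\in(0,\pi)$. As $t\to+\infty$,
\[
Z(t\lambda_+,t\lambda_-)\sim\frac{\sin(\pi g)\sin(\phi/g)}{\sin(\pi/m)\sin\phi}\,
\exp\Big(-\frac{\Gamma(m/2)\Gamma(-1/d)}{\sqrt\pi}\cos\frac\phi d\;|tE_+|^{1/d}\Big).
\]
If $Q>1$ and $\PP(y_\ell=\lambda_+)=1/Q$, the prefactor is $Q^{-1/2}$.
\end{corollary}

The value $Q^{-1/2}$ is the ratio of the Affleck--Ludwig boundary degeneracies \cite{AL} for fixed and free spins. All of our statements concern the continuum, and we do not prove convergence of any lattice model.

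\subsection{Earlier Work and Outline}

In physics, $\mu_\ell$ corresponds to the boundary field $\phi_{1,3}$, which generates an integrable perturbation \cite{GZ,LSS}. The perturbed partition functions are expected to be eigenvalues of the transfer matrices of Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ1,BLZ2}, which also describe the anisotropic Kondo model \cite{FLS}. Dorey and Tateo \cite{DT}, and then \cite{BLZ3}, related these eigenvalues to differential equations. Theorem \ref{main} proves this picture for CLE, with the spin probability as a free parameter. For the Ising model, which is a free fermion theory, the answer was found by Chatterjee \cite{Cha}. We know of no earlier proof for any other value of $\kappa$.

On the probabilistic side, the two-point boundary function of SLE goes back to Schramm and Zhou \cite{SZ}. Jokela, J\"arvinen and Kyt\"ol\"a \cite{JJK} predicted Coulomb gas formulas for the multi-point functions of one curve, and Fakhry and Zhan \cite{FZ} proved that these functions exist. The closest result for CLE is that of Cai \cite{Cai}, who computes the four-point boundary connectivities. Two ideas from that paper reappear in Section \ref{CLEsec}: a loop rooted on the boundary is a limit of chordal curves, and a certain subleading term must vanish. Screened Coulomb gas martingales are standard \cite{Dub,JJK}. The uniqueness argument of Section \ref{IntSec} follows the strategy of \cite{BLZ3}, and we prove the version that we need.

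The idea of the proof is to represent a spin by a \emph{dipole}: a unit charge at the boundary point, and an opposite charge that is integrated along a line perpendicular to the boundary. The line passes on the left of the point with weight $\lambda_+$ and on the right with weight $\lambda_-$. Cauchy's determinant bounds these integrals uniformly, and this lets us identify them with the correlation functions by optional stopping. After integration over the circle, the dipoles that point into the disk decouple from those that point out of it. The two factors in each term of \eqref{Zdef} come from these two groups.

Section \ref{Prelim} collects facts about SLE and CLE and proves an integrability estimate. Section \ref{CGsec} introduces the integrals. Section \ref{SLEsec} identifies them for chordal SLE, and Section \ref{CLEsec} for CLE. Section \ref{IntSec} integrates over the circle, and Section \ref{FinalSec} completes the proofs.

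\section{Notation and Preliminaries}\label{Prelim}

We have $1/2<g<1$ and $d=2-2g$. We write $\beta=1-d=2g-1$, $[2]=q+q^{-1}<0$, and
\[
\mm_k=\EE[y_\ell^k]=-\lambda_+\lambda_-\,\frac{\lambda_+^{k-1}-\lambda_-^{k-1}}{\lambda_+-\lambda_-}.
\]
A function of boundary points is \emph{covariant} if it transforms with weight $\beta$ in each of them. A M\"obius covariant function is transported to other domains by this rule.

\subsection{SLE and its Boundary Measure}

Let $\gamma$ be chordal SLE$(\kappa)$ in $\H$ from $0$ to $\infty$, with hulls $K_t$, filtration $\mathcal F_t$, swallowing times $T_z$, and centered Loewner maps
\[
dh_t(z)=\frac{g/2}{h_t(z)}\,dt+dB_t .
\]
A \emph{bubble} is a component of $\H\setminus\gamma$ whose boundary contains an interval of $\R_+$.

We use the following results of \cite{AS}. The local martingale $M_t(x)=(h_t'(x)/h_t(x))^\beta$ tends to zero as $t\uparrow T_x$. The measure $\mu$ on $\gamma\cap\R_+$ has no atoms, and $t\mapsto\mu(K_t)$ is continuous and adapted. Given $\mathcal F_t$, the mean of $\mu$ on $\R_+\setminus K_t$ is $M_t(x)\,dx$. For a stopping time $\tau$, the image of $h_\tau'(x)^d\mu(dx)$ under $h_\tau$ is the measure of the mapped future curve. By \cite{Law,Zhan}, $\mu$ is a constant multiple of the Minkowski content. In particular it is a function of the set $\gamma\cap\R_+$, and it transforms with weight $d$.

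Let $\QQ_x$ be the law with density $x^\beta M_t(x)$ on $\mathcal F_t\cap\{t<T_x\}$. Under $\QQ_x$ the process $B$ has drift $-\beta/h_t(x)$, and $T_x<\infty$. For nonnegative $f$,
\begin{equation}\label{Palm}
\EE\int f(x,B_{\cdot\wedge T_x})\,\mu(dx)=\int x^{-\beta}\,\QQ_x[f(x,B_{\cdot\wedge T_x})]\,dx .
\end{equation}
Indeed, for $f=\mathbf 1_I(x)\mathbf 1_A\mathbf 1\{t<T_x\}$ with $A\in\mathcal F_t$, this is the formula for the conditional mean, and these events form a generating $\pi$-system.

We also need two deterministic bounds. If $x>0$ and $\zeta\in\overline\H$ are unswallowed, Koebe's theorem gives
\begin{equation}\label{Koebe}
\frac{h_t'(x)}{|h_t(x)-h_t(\zeta)|}\le\frac4{|x-\zeta|\wedge\dist(x,\gamma[0,t])},\qquad
\frac{h_t'(x)}{h_t(x)}\le\frac4{\dist(x,\gamma[0,t])}.
\end{equation}
Since $h_t$ is convex to the right of the hull,
\begin{equation}\label{convex}
h_t'(x)\,(x'-x)\le h_t(x')-h_t(x),\qquad x'>x .
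\end{equation}

\subsection{Conformal Loop Ensembles}

We use the construction of CLE from the exploration tree \cite{She,MS3,MS4}. The ensemble is conformally invariant and locally finite, and its loops are continuous. In $\H$, for $a\in\R$, it is coupled with an SLE$(\kappa;\kappa-6)$ curve $\eta_a$ from $a$ to $\infty$ with force point $a^-$. Write $W_t\ge O_t$ for the images of the tip and of the force point.
\begin{enumerate}
\item[(C1)] The excursions of $W-O$ trace initial pieces of loops, counterclockwise. Every loop that meets both $(-\infty,a)$ and $(a,\infty)$ has such a piece. It starts at the loop's last real point $o$ to the left of $a$, and it contains all visits of the loop to $(a,\infty)$.
\item[(C2)] Let $\tau$ be a stopping time of $\eta_a$. If $W_\tau=O_\tau$, the unexplored domain contains a fresh CLE. Otherwise the current loop is completed by a chordal SLE$(\kappa)$ from the tip to $o$, and the bubbles on its right contain independent CLEs.
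\item[(C3)] There is a finite constant $K'$ such that $\EE\sum_\ell\mu_\ell(dx)\mu_\ell(dx')=K'|x-x'|^{-2\beta}dx\,dx'$.
\end{enumerate}
The form of (C3) is forced by covariance. For the finiteness of $K'$ and the existence of the $\mu_\ell$, see \cite[Sections 1.2, 2.1 and 2.2]{Cai}.

\subsection{Integrability Estimates}

Fix $0<x_1<\dots<x_n$, and write $T=T_{x_1}$ and $\QQ=\QQ_{x_1}$. All of our martingales will be dominated by means of
\[
R:=\prod_{j=2}^n\big(1\wedge\dist(x_j,\gamma[0,T))\big)^{-\beta}.
\]

\begin{lemma}\label{Rlemma}
Locally uniformly in $x$, the variable $R$ is bounded in $L^r(\PP)$ for some $r>1$ and in $L^3(\QQ)$. Moreover $T_{x_2}>T$ holds $\QQ$-almost surely.
\end{lemma}

\begin{proof}
For $j\ge2$ put $\delta_j=h_t(x_j)-h_t(x_1)$, $\Upsilon_j=\delta_j/h_t'(x_j)$ and $J_j=\delta_j/h_t(x_j)$. The complement of $K_t$, its mirror image and $(-\infty,x_1]$ has conformal radius $4\Upsilon_j$ at $x_j$. Hence $\Upsilon_j\le\dist(x_j,\gamma[0,t])$. In the clock $u$ defined by $\Upsilon_j=\Upsilon_j(0)e^{-gu/2}$, It\^o's formula gives $d\log\delta_j=-g\,du/(2J_j)$ and
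\[
dJ_j=\big(\vartheta-\tfrac g2+(1-\tfrac g2)(1-J_j)\big)\,du+\sqrt{J_j(1-J_j)}\,d\tilde B_u ,
\]
where $\vartheta=0$ under $\PP$ and $\vartheta=\beta$ under $\QQ$. Kill this diffusion when it leaves $(0,1)$, which does not happen before $T$, and let $L$ be its generator. Under $\PP$ both endpoints are accessible. Under $\QQ$ only $1$ is accessible, and $0$ is an entrance boundary. So under $\QQ$ the process $\delta_j$ has a positive limit, which proves the last claim.

There is a positive eigenfunction $L\varphi_0=-\frac g2\nu_0\varphi_0$, namely
\[
\varphi_0=J^\beta(1-J)^{1-g},\ \ \nu_0=1\ \text{ under }\PP;\qquad
\varphi_0=(1-J)^{3g-1},\ \ \nu_0=3\beta+1\ \text{ under }\QQ .
\]
The expected lifetime $e(J)$ is bounded, satisfies $Le=-1$, and vanishes at the accessible endpoints. Fix $0<\nu<\nu_0$ and $A>g\nu$. For small $c>0$ the function $\varphi=\varphi_0+c(1+Ae)$ is bounded above and below and satisfies $(L+g\nu/2)\varphi\le0$.

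Let $\eta>0$ be small and let $r_0=\frac12\eta^2\min_j(x_j-x_{j-1})$. Let $N_j$ be the martingale part of $\log\varphi(J_j)$, started when $\Upsilon_j$ reaches $r_0$. Then $(r_0/\Upsilon_j)^\nu\le C\,\mathcal E(N_j)$, where $\mathcal E$ is the stochastic exponential. Split $N_j=N_j'+N_j''$ according to whether or not $J_j\in[\eta,1-\eta]$, so that $\mathcal E(N_j)=\mathcal E(N_j')\mathcal E(N_j'')$.

If $i<j$ and both $J_i$ and $J_j$ lie in $[\eta,1-\eta]$, then $\delta_i\ge\eta^2h_t(x_j)$. By \eqref{convex} this forces $\Upsilon_i\ge\eta^2(x_j-x_i)>r_0$. Thus the $N_j'$ are orthogonal, and $\prod_j\mathcal E(N_j')$ has mean at most one.

The process $\varphi(J_j)$ is a bounded supermartingale, and $\varphi$ is minimal at the accessible endpoints. So the expected total quadratic variation of $N_j$, as a function of the starting point, is bounded and vanishes at those endpoints. By Dini's theorem, that of $N_j''$ tends to zero uniformly as $\eta\to0$. Khas'minskii's lemma then shows that any given moment of $\mathcal E(N_j'')$ is bounded once $\eta$ is small. By H\"older's inequality, $\prod_j\Upsilon_j(T)^{-\nu'}$ has bounded mean for every $\nu'<\nu$. This suffices, because $\beta<1$ and $3\beta<3\beta+1$.
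\end{proof}

\begin{lemma}\label{sigmalemma}
There are stopping times $\sigma_r$, $0<r<x_1$, with $\dist(x_1,\gamma[0,\sigma_r\wedge T])\ge r$ and the following properties. Under $\PP$ we have $\sigma_r=\infty$ for small $r$. Under $\QQ$ we have $\sigma_r<T$ and $\sigma_r\uparrow T$, and $r^{-\beta}/M_{\sigma_r}(x_1)$ is bounded in $L^2$.
\end{lemma}

\begin{proof}
We use the radial parametrization of \cite{Law}. Define $\Upsilon$ and $J$ as above, with the pair $(x_1,x_j)$ replaced by $(\max(K_t\cap\R),x_1)$. Let $\sigma_r$ be the time at which $\Upsilon=r$. Then $M_t(x_1)=(J/\Upsilon)^\beta$. Under $\QQ$ we have $dJ=g(1-\frac32J)\,du+\sqrt{J(1-J)}\,d\tilde B_u$, started and reflected at $1$. This process never reaches $0$, so $u\to\infty$ as $t\uparrow T$. It dominates its stationary version, whose density is proportional to $J^{\beta}(1-J)^{g-1}$. Hence $J^{-2\beta}$ has bounded mean.
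\end{proof}

\section{The Coulomb Gas Integrals}\label{CGsec}

\subsection{Definition}

Let $\s(\zeta)=2\sin(\zeta/2)$. A \emph{word} is a sequence of letters $V,v,S$, with charges $1,\frac12,-1$, whose total charge is zero. Assign to its letters, in order, complex numbers $\zeta_a$ with $\Re\zeta_1<\dots<\Re\zeta_k<\Re\zeta_1+2\pi$. With $e_a$ denoting the charges, put
\[
\Phi=\prod_{a<b}\s(\zeta_b-\zeta_a)^{2ge_ae_b}\,\exp\Big(-ip\sum_ae_a\zeta_a\Big).
\]
All the sines have positive real part, and we use principal powers. Except in Section \ref{IntSec}, $p=1-g$.

The letters $V$ and $v$ sit at fixed real \emph{marked points}. Each letter $S$ is integrated over a vertical line with respect to $c_0\,dt/2\pi$, where $t$ is its imaginary part and
\[
c_0=\frac{\Gamma(g)\Gamma(2g)}{\Gamma(3g-1)} .
\]
We denote the result by $\br{\text{word}}$ and extend it linearly. It converges since $|\Re p|<g$, and by Cauchy's theorem it does not depend on the choice of the lines. Moving the first letter to the end, with $\zeta_1\mapsto\zeta_1+2\pi$, multiplies it by $e^{-2\pi ipe_1}$. We write $\br{\cdot}_0$ for the flat version, in which $\s(\zeta)=\zeta$ and $p=0$. It converges since $2g>1$.

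Our words have letters $V$ at angles $\theta_1<\dots<\theta_n$. Some of them also have two letters $v$ at $O<W<\theta_1$, and then we put $\epsilon=W-O$. Let $\Delta$ be the determinant of the matrix $1/\s(w-\theta)$, with rows indexed by the integration variables $w$ and columns by the $\theta_j$. Let $\Delta_O$ and $\Delta_W$ be the same determinant with an extra column for $O$ or for $W$. Cauchy's determinant formula gives, in the two cases,
\begin{equation}\label{Cauchy}
|\Phi|=|\Delta|^{2g}\,\big|e^{-p\sum t}\big|,\qquad
|\Phi|=\s(\epsilon)^{g/2}\,|\Delta_O\Delta_W|^g\,\big|e^{-p\sum t}\big| .
\end{equation}

Let $(\alpha,\alpha')$ be either $(\lambda_+,\lambda_-)$ or $(\lambda_-,\lambda_+)$. Put
\[
K=\frac{\Gamma(2g)\Gamma(1-g)}{\Gamma(3g-1)\Gamma(d)},\qquad
\mathsf w=\frac{\alpha q^{-1}+\alpha'q}{(\alpha-\alpha')(q^{-1}-q)},\qquad
\D=\alpha\,SV+\alpha'\,VS,
\]
\[
\T^{\alpha}=-\frac{\alpha'[2]\,vSv+(\alpha-\alpha')\,Svv}{K\alpha'},\qquad
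\T^{\alpha'}=-\frac{\alpha[2]\,vSv+(\alpha'-\alpha)\,vvS}{K\alpha}.
\]
For $y\in\{\lambda_+,\lambda_-\}$ we define, summing over the two choices of $(\alpha,\alpha')$,
\begin{equation}\label{CF}
C_n(\theta)=\sum\mathsf w\,\br{\D^n},\qquad
F_n^y(O,W;\theta)=\s(\epsilon)^{3g/2-1}\sum\mathsf w\,\br{\T^y\D^n}.
\end{equation}
From now on $C_n$ denotes this function. The function $F_n^y$ will describe a partly drawn loop of spin $y$ that has still to travel from $W$ to $O$.

The two weights $\mathsf w$ are complex conjugates and sum to one. Also $\br{VS}=q^{-2}\br{SV}$. It follows that $C_0=1$ and $C_1=0$.

To pass to the half-plane, fix $z\in\H$ and let $\theta(x)=\arg\frac{x-z}{x-\bar z}$. For $0<x_1<\dots<x_n$ put
\[
F_n^y(x;z)=\prod_j\theta'(x_j)^\beta\;F_n^y\big(\theta(-\infty),\theta(0);\theta(x_1),\dots,\theta(x_n)\big).
\]
The map $\zeta\mapsto-\bar\zeta$ reverses words and conjugates $\Phi$. Reversal exchanges the two choices of $(\alpha,\alpha')$. Therefore
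\begin{equation}\label{reflect}
F_n^y(x;z)=\prod_jx_j^{-2\beta}\;\overline{F_n^y(1/x_n,\dots,1/x_1;1/\bar z)} .
\end{equation}
In the same way, reflecting the points conjugates $C_n$.

\subsection{The Martingale and its Size}

\begin{lemma}\label{mart}
The process $N_t=\prod_jh_t'(x_j)^\beta\,F_n^y(h_t(x);h_t(z))$ is a local martingale for $t<T_{x_1}\wedge T_z$.
\end{lemma}

\begin{proof}
Let $\cc=\s'/\s$ and $\cc_a=\cc(\zeta_a-W)$. With $a$ running over the letters other than the one at $W$, put
\[
\mathcal A=\tfrac12\partial_W^2+\tfrac g2\sum_a\big(\cc_a\partial_a+(ge_a^2+(g-1)e_a)\,\cc_a'\big).
\]
The identities $\cc'=-\cc^2-\frac14$ and $\cc_a\cc_b+\cc(\zeta_a-\zeta_b)(\cc_a-\cc_b)=-\frac14$ give $\mathcal A\Phi=(g^2/32-p^2/8)\Phi$. A letter $S$ contributes the total derivative $\frac g2\partial_a(\cc_a\Phi)$, which integrates to zero.

The function $\s(\epsilon)^{1-3g/2}$ is an eigenfunction of the operator in which only the term for $O$ is kept. Its eigenvalue is $-(1-\frac{3g}2)(1-\frac g2)/8$, which is the same number because $p=1-g$. Hence $F_n^y$ is annihilated by
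\[
\tfrac12\partial_W^2+(1-\tfrac{3g}2)\,\cc(\epsilon)\,\partial_W-\tfrac g2\,\cc(\epsilon)\,\partial_O
+\tfrac g2\sum_j\big(\cc(\theta_j-W)\partial_j+\beta\,\cc'(\theta_j-W)\big).
\]
This is the martingale equation for radial SLE$(\kappa;\kappa-6)$ with force point $O$ and weight $\beta$ at each $\theta_j$. By \cite{SW}, that process is a time change of $\gamma$ as seen from $z$, up to $T_z$.
\end{proof}

\begin{lemma}\label{bound}
Let $b_j(x;z)=\sum_\zeta|x_j-\zeta|^{-1}$, where $\zeta$ runs over $0$, $z$ and the other $x_i$. Then $|F_n^y(x;z)|\le C\prod_jb_j^\beta$, with $C$ independent of $x$ and $z$.
\end{lemma}

\begin{proof}
For a marked point $\zeta$, let $\rho_\zeta$ be the distance on the circle to its nearest marked neighbor. Put each line in the middle third of its gap, so that it is at distance at least $\rho_\zeta/3$ from every marked point $\zeta$.

Expand the two determinants in \eqref{Cauchy}. In each term, a variable $w$ is matched to a column $\zeta$ of $\Delta_O$ and a column $\zeta'$ of $\Delta_W$. Let $r,r'$ be the distances from its line to these points. Since $1/2<g<1$ and $p<g$,
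\begin{equation}\label{edge}
\int|\s(w-\zeta)\,\s(w-\zeta')|^{-g}e^{p|t|}\,dt\le C\max(r,r')^{-\beta}.
\end{equation}
Regard $w$ as an edge joining $\zeta$ and $\zeta'$. The edges form a path from $O$ to $W$, together with some cycles. Some edge of the path joins points at distance at least $\s(\epsilon)/(n+1)$. The other $n$ edges can be assigned bijectively to the $\theta_j$, each to one of its own endpoints. The term is thus at most $C\,\s(\epsilon)^{g/2-\beta}\prod_j\rho_{\theta_j}^{-\beta}$, and so $|F_n^y|\le C\prod_j\rho_{\theta_j}^{-\beta}$. Finally,
\[
\frac{\theta'(x)}{|\s(\theta(x')-\theta(x))|}=\frac{|x'-z|}{|x'-x|\,|x-z|}\le\frac1{|x'-x|}+\frac1{|x-z|}.\qedhere
\]
\end{proof}

\subsection{Asymptotics}

There are three degenerations to consider: the loop closes up, the curve hits a point, or the curve swallows several points together.

\begin{lemma}\label{collide}
As $\epsilon\downarrow0$, locally uniformly in $W$ and $\theta$,
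\[
F_n^y(O,W;\theta)=C_n(\theta)+\frac{y\,\epsilon^\beta}{K\mm_2}\,C_{n+1}(W,\theta)+O(\epsilon).
\]
Moreover $F_0^y\equiv1$.
\end{lemma}

\begin{proof}
Since $g<1$, we may slide the line of $Svv$ onto $O$ and the line of $vvS$ onto $W$. In the first case the integrand is that of $vSv$ times $q$ on the upper half of the line, and times $q^{-1}$ on the lower half. In the second case the two factors are exchanged. By Cauchy's theorem,
\[
Svv+vvS=[2]\,vSv+\frac{c_0\sin\pi g}\pi\int_O^W dw ,
\]
where the last term has the integrand of $vSv$. Call this term $K\mathsf I$. Then $\T^y=\mathsf I+y(\alpha\,Svv+\alpha'\,vvS)/(K\mm_2)$.

We have $K=c_0\sin(\pi g)B(1-g,1-g)/\pi$, with $B$ the beta function. So $\s(\epsilon)^{3g/2-1}\br{\mathsf I\D^n}=\br{\D^n}+O(\epsilon)$. In the other terms, keep the lines away from $O$ and $W$. Then $vv$ merges into $V$, up to a factor $\s(\epsilon)^{g/2}(1+O(\epsilon))$. This proves the expansion.

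For $n=0$, the equation in Lemma \ref{mart} says that $\partial_\epsilon F_0^y$ is a multiple of $\s(\epsilon)^{\beta-1}$. The multiple is zero, because $C_1=0$ gives $F_0^y=1+O(\epsilon)$.
\end{proof}

\begin{lemma}\label{hit}
Suppose $x_1\to0$, while $x_2,\dots,x_n$ converge to distinct positive limits and $z$ converges in $\H$. Then $x_1^\beta F_n^y(x;z)\to y\,F_{n-1}^y(x_2,\dots,x_n;z)$.
\end{lemma}

\begin{proof}
We first check the relation
\begin{equation}\label{Serre}
vSS-[2]\,SvS+SSv=0 .
\end{equation}
Slide both lines onto $v$, and symmetrize in their heights $t_1,t_2$. If the heights have the same sign, the three words acquire the phases $\frac{[2]}2q^{\mp1}$, $\frac{[2]}2$ and $\frac{[2]}2q^{\pm1}$. If the signs differ, they acquire $\frac{[2]}2$, $1$ and $\frac{[2]}2$. In both cases the combination vanishes.

Let $\delta=\theta_1-W\to0$, and multiply by $\delta^\beta$. A word containing $vV$ tends to zero. In a word containing $vSV$, write the middle variable as $W+\delta(\frac12+i\tau)$. By \eqref{Cauchy} the integrand is dominated by $(1+|\tau|)^{-2g}$ times an integrable function of the other variables. Cauchy's beta integral gives
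\[
\frac1{2\pi}\int(\tfrac12+i\tau)^{-g}(\tfrac12-i\tau)^{-2g}\,d\tau=\frac1{c_0},
\]
so $vSV\to v$. By \eqref{Serre} it follows that $vSSV\to[2]\,Sv$. Therefore
\[
v\,\D\to\alpha\,v,\qquad
\big(\alpha[2]\,Sv+(\alpha'-\alpha)\,vS\big)\D\to\alpha'\big(\alpha[2]\,Sv+(\alpha'-\alpha)\,vS\big).
\]
That is, $\T^y\D\to y\,\T^y$ for both values of $y$.
\end{proof}

\begin{lemma}\label{swallow}
Let $2\le k\le n$ and $\lambda_++\lambda_-\ne0$. Suppose that $C_k$ is real and M\"obius covariant. Then its half-plane version equals $\br{\D^k}_0$, for both choices of $(\alpha,\alpha')$.

Suppose further that $x_1\to0$, that $\eta:=x_k-x_1=o(x_1)$, and that $(x_j-x_1)/\eta$ converges to distinct limits $\xi_j$ for $j\le k$. Let the other $x_j$ converge to distinct positive limits, and let $z$ converge in $\H$. Then
\[
\eta^{k\beta}F_n^y(x;z)\to C_k(\xi)\,F_{n-k}^y(x_{k+1},\dots,x_n;z).
\]
\end{lemma}

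\begin{proof}
The half-plane version of $C_k$ does not depend on $z$. Sending $z\to i\infty$, with domination from \eqref{Cauchy}, shows that it equals $\sum\mathsf w\br{\D^k}_0$. Both flat brackets are real, by the symmetry $t\mapsto-t$. The weights are not real, since $\lambda_++\lambda_-\neq0$. So the two brackets are equal.

For the second claim, call $\theta_1,\dots,\theta_k$ and the $k$ lines of their dipoles \emph{inner}. Place the inner lines at distance of order $\eta$ from the inner points, and rescale their variables by $\eta$. Place the line of $vvS$, if there is one, midway between $W$ and $\theta_1$. Keep all other lines fixed.

Expand \eqref{Cauchy} again. By \eqref{edge}, a term that matches an inner line with an outer column has integral $O(\eta^{-(k-1)\beta}x_1^{-\beta})=o(\eta^{-k\beta})$. After rescaling, the remaining terms are dominated by a fixed integrable function. The inner letters have total charge zero, so their interaction with the outer letters tends pointwise to one. The limit is therefore the product of $\br{\D^k}_0$ and the bracket of the outer letters.
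\end{proof}

\section{Chordal SLE with Decorated Bubbles}\label{SLEsec}

In this section we assume $\lambda_+>|\lambda_-|$. Then $\mm_k>0$ for all $k\ge2$.

Suppose that $C_1,\dots,C_n$ are nonnegative and covariant, and write $C^U$ for their versions in a bubble $U$. On $\{0<x_1<\dots<x_n\}$ define
\begin{equation}\label{calG}
\mathcal G_n^y(dx)=\EE\sum_{A\subset\{1,\dots,n\}}y^{|A|}\prod_{j\in A}\mu(dx_j)\prod_UC^U\big(x_j:j\notin A,\ x_j\in\partial U\big)\prod_{j\notin A}dx_j .
\end{equation}
For $y=\lambda_+$ this is a positive measure, and it dominates the one for $y=\lambda_-$ term by term.

\begin{proposition}\label{chordal}
For every $n\ge0$, the function $F_n^y(x;z)$ does not depend on $z$ and is a density of $\mathcal G_n^y$. The function $C_{n+1}$ is nonnegative and M\"obius covariant.
\end{proposition}

\begin{proof}
The second statement follows from the first. Let $\EE_y$ denote the average over the spin. Lemma \ref{collide} gives
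\begin{equation}\label{root}
C_{n+1}(W,\theta)=K\lim_{\epsilon\downarrow0}\epsilon^{-\beta}\,\EE_y[y\,F_n^y(O,W;\theta)] .
\end{equation}
The right side is covariant because $F_n^y$ is independent of $z$. It is nonnegative by \eqref{calG}, because $\mm_{|A|+1}\ge0$.

We prove the first statement by induction, the case $n=0$ being in Lemma \ref{collide}. We drop $y$ from the notation and use $T$, $\QQ$, $R$ and $\sigma_r$ from Section \ref{Prelim}.

\medskip\noindent\emph{Step 1: the density of $\mathcal G_n$.}
Let $U$ be the bubble swallowed at time $T$, and let $x_1,\dots,x_k$ be the points on its boundary. Put
\begin{align*}
\Xi&=C_k^U(x_1,\dots,x_k)\prod_{j>k}h_T'(x_j)^\beta\,F_{n-k}\big(h_T(x_{k+1}),\dots,h_T(x_n)\big),\\
\Xi^*&=y\prod_{j\ge2}h_T'(x_j)^\beta\,F_{n-1}\big(h_T(x_2),\dots,h_T(x_n)\big).
\end{align*}
By induction these do not involve $z$. As $t\uparrow T$, the maps $(h_t-h_t(x_1))/h_t'(x_1)$ converge to a conformal map of $U$ onto $\H$. This is Carath\'eodory's kernel theorem, applied to the domains doubled by reflection. Lemma \ref{bound} with $z\to\infty$, the same bound for $\br{\D^k}_0$, and \eqref{Koebe}--\eqref{convex} now give $|\Xi|,|\Xi^*|\le CR$.

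In \eqref{calG}, the point $x_1$ either lies on a bubble or is sampled from $\mu$. In the first case we use the Markov property at $T$. In the second we use it at the inverse times of $t\mapsto\mu(K_t)$, and then apply \eqref{Palm}. It follows that $\mathcal G_n$ has the density
\[
G(x)=\EE[\Xi]+x_1^{-\beta}\,\QQ[\Xi^*],
\]
which is finite by Lemma \ref{Rlemma}.

\medskip\noindent\emph{Step 2: optional stopping.}
On $\{T<T_z\}$ we have $N_t\to\Xi$ as $t\uparrow T$, $\PP$-almost surely. For $k=1$ this follows from Lemma \ref{bound} and $M_t(x_1)\to0$, since $C_1=0$. For $k\ge2$ it follows from Lemma \ref{swallow}, because $M_t(x_1)\to0$ gives
\[
h_t(x_k)-h_t(x_1)\asymp h_t'(x_1)=o(h_t(x_1)).
\]
On the same event, Lemmas \ref{Rlemma} and \ref{hit} give $N_t/M_t(x_1)\to\Xi^*$, $\QQ$-almost surely.

By Lemma \ref{bound} and \eqref{Koebe}, $|N_t|\le C(x,z)\,r^{-\beta}R$ up to time $\sigma_r$, for small $r$. So optional stopping applies up to $\sigma_r$. By Lemmas \ref{Rlemma} and \ref{sigmalemma}, the ratio $N_{\sigma_r}/M_{\sigma_r}(x_1)$ on $\{\sigma_r<T_z\}$ is bounded in $L^{6/5}(\QQ)$.

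Let $\tau\le T_z$ be a stopping time with $\QQ(T=T_z=\tau)=0$. Stop at $\tau\wedge T\wedge\sigma_r$, change measure on the event that $\sigma_r$ comes first, and let $r\to0$. This gives
\begin{equation}\label{stop}
F_n(x;z)=\lim_{r\to0}\EE[N_{\tau\wedge T};\,\tau\wedge T<\sigma_r]+x_1^{-\beta}\,\QQ[\Xi^*;\,T\le\tau].
\end{equation}

\medskip\noindent\emph{Step 3: a distant $z$ has little effect.}
Let $1\le l\le n$. Suppose that $(x_1,\dots,x_l)$ stays in a compact set of configurations, while $z,x_{l+1},\dots,x_n$ have modulus at least $4\Lambda$, with $\Lambda$ large. Let $\tau$ be the time at which $\gamma$ reaches radius $\Lambda$, and let $R_l$ be the variable $R$ for the first $l$ points. Lemma \ref{bound} and \eqref{Koebe}--\eqref{convex} give, up to time $\tau\wedge T$,
\[
|N_t|\le C\,(1+M_t(x_1))\,R_l\,\prod_{j>l}b_j(x;z)^\beta .
\]
Hence \eqref{stop} becomes
\begin{equation}\label{far}
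\Big|F_n(x;z)-\EE[\Xi;T\le\tau]-x_1^{-\beta}\QQ[\Xi^*;T\le\tau]\Big|\le\omega(\Lambda)\prod_{j>l}b_j(x;z)^\beta ,
\end{equation}
where $\omega(\Lambda)=C\,\EE[R_l;\tau<T]+C\,\QQ[R_l;\tau<T]$. By Lemma \ref{Rlemma}, $\omega(\Lambda)\to0$ uniformly on the compact set. Note that the two expectations in \eqref{far} do not depend on $z$.

Taking $l=n$, we see that $F_n(x;z)\to G(x)$ locally uniformly as $z\to\infty$. In particular $G$ is continuous. SLE is reversible \cite{MS3}, and both $\mu$ and the real functions $C_k$ are covariant under reflections as well as M\"obius maps. So $\mathcal G_n$ is covariant under $x\mapsto1/x$. By \eqref{reflect} we conclude that, locally uniformly,
\begin{equation}\label{near}
F_n(x;z)\to G(x)\qquad\text{as }z\to0 .
\end{equation}

\medskip\noindent\emph{Step 4: swallowing $z$.}
On $\{T_z<T\}$ we have $h_t(z)\to0$ as $t\uparrow T_z$. So \eqref{near} gives $N_{T_z}=\prod_jh_{T_z}'(x_j)^\beta\,G(h_{T_z}(x))$.

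We claim that $N_t\to\Xi$ also on $\{T_z=T\}$, where $z\in U$. If $k=n$, then as seen from $z$ the angles $\theta_j$ converge to distinct limits, while $O$ and $W$ merge at a further point. In this case the claim is Lemma \ref{collide}.

Now let $k<n$. Then $h_t(z)$ and $h_t(x_1),\dots,h_t(x_k)$ tend to zero, and the other points have positive limits. Fix $\tilde z\in\H$ with $|\tilde z|\le1/(4\Lambda)$, and let $\tilde N_t$ be $N_t$ with $h_t(z)$ replaced by $\tilde z$. Exactly as in Step 2, $\tilde N_t\to\Xi$. Apply \eqref{far}, reflected by \eqref{reflect}, to both $h_t(z)$ and $\tilde z$, with $l=n-k$. For $j\le k$ the products $h_t'(x_j)\,b_j$ have a bounded upper limit by \eqref{Koebe}, and the bound does not depend on $\tilde z$. Thus $\limsup|N_t-\tilde N_t|\le C\omega(\Lambda)$ with a random $C$ that does not depend on $\Lambda$. Letting $\Lambda\to\infty$ proves the claim.

Since $t\mapsto\mu(K_t)$ is continuous, \eqref{Palm} shows that $\QQ(T=T_z)=0$ for almost every $x_1$. For such $x_1$ we take $\tau=T_z$ in \eqref{stop} and obtain
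\[
F_n(x;z)=\EE[\Xi;T\le T_z]+x_1^{-\beta}\QQ[\Xi^*;T\le T_z]+\EE\Big[\prod_jh_{T_z}'(x_j)^\beta G(h_{T_z}(x));\,T_z<T\Big].
\]
By the Markov property at $T_z$, the last term equals $\EE[\Xi;T_z<T]+x_1^{-\beta}\QQ[\Xi^*;T_z<T]$. The same identity for $|\Xi|$ and $|\Xi^*|$ justifies the limit $r\to0$. Hence $F_n(x;z)=G(x)$ for almost every $x$, and for all $x$ by continuity.
\end{proof}

\section{The Correlation Functions of CLE}\label{CLEsec}

We now show that $C_n$ is the density of $\mathcal C_n$, assuming at first that $\lambda_+>|\lambda_-|$. Proposition \ref{chordal} gives $F_1^y(x)=yx^{-\beta}$. By \eqref{root}, $C_2(x,x')=K\mm_2|x-x'|^{-2\beta}$. So the first task is to match the constant in (C3).

\begin{lemma}\label{KK}
$K'=K$.
\end{lemma}

\begin{proof}
Let $I\subset(1,\infty)^2$ be a product of two disjoint compact intervals. Run $\eta_0$ until the first time $\tau$ at which $W-O=\epsilon$, or $t=\epsilon$, or $|W|=1/10$. By scaling, the first alternative occurs with probability tending to one as $\epsilon\to0$. Near the two intervals, the Loewner map at time $\tau$ is within $O(\epsilon)$ of the identity.

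Let $H(x)$ be the two-point density of the boundary measure of the chordal SLE in (C2), with $H=0$ if $W_\tau=O_\tau$. In $(\H,0,\infty)$ this density is $x_1^{-\beta}\QQ[\Upsilon_2(T)^{-\beta}]\ge x_1^{-\beta}(x_2-x_1)^{-\beta}$. By covariance, $H\ge c\,(W_\tau-O_\tau)^\beta$ on $I$.

Let $\bar F=\EE_y[F_2^y]$, transported to the unexplored domain. By Proposition \ref{chordal}, the bubbles contribute $\bar F-\mm_2H$ to it. By (C2) and (C3),
\[
\frac{K'}K\int_IC_2=\mathcal C_2(I)=\EE\int_I\Big(\mm_2H+\frac{K'}K\,(\bar F-\mm_2H)\Big).
\]
Since $\EE_y[y]=0$, Lemma \ref{collide} gives $\bar F=C_2+O(\epsilon)$. Therefore $(1-K'/K)\,\EE\int_IH=O(\epsilon)$. But $\EE\int_IH\ge c\,\epsilon^\beta$ and $\beta<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part one]
Suppose that $\mathcal C_k=C_k\,dx$ for all $k\le n$. Let $f(x_0,x)\ge0$ be continuous with compact support in $\{x_0<x_1<\dots<x_n\}$, and let $r>0$ be small.

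For $x_0\in\ell\cap\R$ put $a=2^{-k}\lfloor2^kx_0\rfloor$. Call the pair $(\ell,x_0)$ \emph{$k$-good} if $\ell$ meets $(-\infty,a)$ and the piece of $\ell$ from the point $o$ of (C1) to $x_0$ has diameter less than $r$. This property is monotone in $k$. Because $\mu_\ell$ has no atoms, $\mu_\ell$-almost every $x_0$ is a limit from the left of points of $\ell$. By the continuity of $\ell$, such a pair is $k$-good for large $k$.

For a good pair, stop $\eta_a$ when it reaches $x_0$ along $\ell$. Its hull is then enclosed by the piece and the segment $[o,x_0]$. So $\epsilon=W-O=O(r)$, $W=x_0+O(r)$, and the Loewner map is within $O(r)$ of the identity near $x_1,\dots,x_n$.

For fixed $a$, and one excursion at a time, integration against $\mu_\ell(dx_0)$ is integration against a continuous adapted increasing process. Hence (C2) applies at these times. By induction and Proposition \ref{chordal}, the conditional contribution to $\mathcal C_{n+1}$ has density $\EE_y[yF_n^y]$ in the remaining variables. Put
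\[
\pi_{k,r}(dx_0)=\EE\sum_\ell\mathbf 1\{(\ell,x_0)\text{ is $k$-good}\}\,\epsilon^\beta\,\mu_\ell(dx_0).
\]
Then \eqref{root} and monotone convergence give
\[
\int f\,d\mathcal C_{n+1}=\lim_{k\to\infty}\iint f(x_0,x)\Big(\frac{C_{n+1}(x_0,x)}K+o(1)\Big)\,dx\,\pi_{k,r}(dx_0),
\]
where $o(1)\to0$ as $r\to0$, uniformly in $k$. For $n=1$ the left side is known from Lemma \ref{KK}, and $C_2>0$. So $\pi_{k,r}$ converges vaguely to $K\,dx_0$, as $k\to\infty$ and then $r\to0$. Using this for general $n$ gives $\mathcal C_{n+1}=C_{n+1}\,dx$.

It remains to remove the assumption $\lambda_+>|\lambda_-|$. We have $\mathcal C_n=\sum_\pi\prod_{A\in\pi}\mm_{|A|}\,\mathcal C_\pi$, where $\pi$ is a partition without singletons that records which of the loops coincide. The positive measures $\mathcal C_\pi$ do not depend on the spins, and we have just shown that they are locally finite. Both $\mathcal C_n$ and $C_n$ are polynomials in $(\lambda_+,\lambda_-)$, so they agree for all values.
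\end{proof}

\section{Integration over the Circle}\label{IntSec}

In this section $g$ and $p$ are independent complex parameters with $|\Re p|<\Re g<1$, and $d=2-2g$.

\subsection{The Differential Equation}

Consider the perturbed Bessel equation
\begin{equation}\label{Bessel}
(r\partial_r)^2\varphi=(p^2+r^2+\xi r^{2g})\,\varphi .
\end{equation}
Let $\varphi_p$ be the solution that equals $(r/2)^p/\Gamma(1+p)$ times a power series in $r^2$ and $\xi r^{2g}$ with constant term one. Let $f$ be the solution with
\begin{equation}\label{recessive}
f(r;\xi)\sim r^{-1/2}\exp\Big(-\sum_{k\ge0}\binom{1/2}k\xi^k\frac{r^{1-kd}}{1-kd}\Big),\qquad r\to\infty .
\end{equation}
Let $B_p(\xi)=\sum_kb_k(p)\xi^k$ be the Wronskian of $f$ and $\varphi_p$, divided by its value at $\xi=0$.

The sum in \eqref{recessive} is an antiderivative of $(1+\xi r^{-d})^{1/2}$. If we use instead the antiderivative that vanishes at a large $r_0$, the Liouville--Green theorem \cite[Chapter 6]{Olv} gives a solution that is holomorphic in $(g,p,\xi)$. Therefore, locally in the parameters,
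\begin{equation}\label{poles}
B_{\pm p}(\xi)=\exp\Big(-\sum_{k\ge1}\binom{1/2}k\xi^k\frac{r_0^{1-kd}}{1-kd}\Big)\times\big(\text{a holomorphic function of }(g,p,\xi)\big).
\end{equation}
In particular each $b_k$ is meromorphic in $(g,p)$.

For real $g>1/2$ and $p=1-g$, the substitution $r=d\,x^{1/d}$, $\xi=d^dE$, $\psi=x^{1/2}\varphi$ turns \eqref{Bessel} into \eqref{ODE}. It sends $f$ to a constant multiple of $\psi_E$. It sends $\varphi_p$ and $\varphi_{-p}$ to solutions with $\psi(0)=0$ and $\psi'(0)=0$, respectively. Hence
\begin{equation}\label{dictionary}
B_p(d^dE)=\psi_E(0)/\psi_0(0),\qquad B_{-p}(d^dE)=\psi_E'(0)/\psi_0'(0).
\end{equation}

\subsection{Factorization of the Integrals}

For $\alpha,\alpha'\in\C$ let
\[
I_n=\int_{0<\theta_1<\dots<\theta_n<2\pi}\br{\D^n}\,d\theta .
\]
Up to a constant factor, \eqref{Cauchy} holds as an upper bound for complex $g$ and $p$, with $\Re g$ in place of $g$. For $\Re g<3/4$, expanding the determinant gives $|\br{\D^n}|\le C\prod_j\rho_{\theta_j}^{-\nu}$ for some $\nu<1/2$, locally uniformly in the parameters. Each gap occurs at most twice in this product. So $I_n$ converges absolutely and is holomorphic for $|\Re p|<\Re g<3/4$.

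\begin{proposition}\label{integral}
Let $c_1=2^d\,\Gamma(1-g)/\Gamma(g)$. As power series in $(\alpha,\alpha')$ with meromorphic coefficients,
\[
\sum_{n\ge0}I_n=B_p\big(c_0c_1(\alpha q+\alpha'q^{-1})\big)\;B_{-p}\big(c_0c_1(\alpha q^{-1}+\alpha'q)\big).
\]
\end{proposition}

\begin{proof}
By analytic continuation it is enough to compare the terms of degree $n$ when $0<g<1/(4n)$ and $p\in i\R$.

\medskip\noindent\emph{Step 1: decoupling the dipoles.}
Slide the line of the $j$th dipole onto $\theta_j$. This is allowed because \eqref{Cauchy} gives $|\Phi|\le C\prod_j|2\sinh(t_j/2)|^{-2g}$, which is now integrable. The $j$th dipole contributes
\[
(\alpha q^{\pm1}+\alpha'q^{\mp1})\,|2\sinh(t_j/2)|^{-2g}e^{-pt_j},\qquad\pm=\operatorname{sgn}t_j .
\]
A pair $j<k$ contributes $\chi(\theta_k-\theta_j;t_j,t_k)$, where
\[
\chi(\theta;t,t')=\frac{\s(\theta)^{2g}\,\s(\theta+it'-it)^{2g}}{\s(\theta+it')^{2g}\,\s(\theta-it)^{2g}},\qquad0<\theta<2\pi .
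\]
Extend $\chi$ periodically. Then $\chi(-\theta;t',t)=\chi(\theta;t,t')=\chi(-\theta;-t,-t')$. By the first identity we may drop the ordering of the angles and divide by $n!$.

If $t<0<t'$, then with $\zeta=e^{i\theta}$,
\[
\chi=\frac{(1-\zeta)^{2g}\,(1-\zeta e^{t-t'})^{2g}}{(1-\zeta e^{-t'})^{2g}\,(1-\zeta e^{t})^{2g}} .
\]
This is holomorphic in the unit disk, continuous on its closure, and equal to $1$ at $\zeta=0$. Rotate all the dipoles with $t_j>0$ by a common angle, and average over that angle. By the mean value property, their interaction with the other dipoles is replaced by $1$. So the proposition holds with $B_{\pm p}(c_1\,\cdot)$ replaced by the series $A_{\pm p}$, where $A_p(\xi)=\sum_ka_k(p)\xi^k$ and
\[
a_k(p)=\frac1{k!}\int_{[0,2\pi]^k\times\R_+^k}\prod_{i<j}\chi(\theta_j-\theta_i;t_i,t_j)\prod_j\frac{e^{-pt_j}\,d\theta_j\,dt_j}{2\pi\,(2\sinh(t_j/2))^{2g}} .
\]
It remains to prove that $a_k=c_1^kb_k$ for $k\le n$.

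\medskip\noindent\emph{Step 2: a common functional equation.}
Moving the first letter to the end gives $\br{(VS)^k}=e^{2\pi ip}\br{(SV)^k}$ for $k\ge1$. By Step 1, up to order $n$ this is the quantum Wronskian relation of \cite{BLZ2}:
\begin{equation}\label{QW}
e^{i\pi p}A_p(q\xi)A_{-p}(q^{-1}\xi)-e^{-i\pi p}A_p(q^{-1}\xi)A_{-p}(q\xi)=2i\sin\pi p .
\end{equation}

The same relation holds for $B$. Since now $d>1$, we have $f\sim r^{-1/2}e^{-r}$ for $|\arg r|\le\pi/2$. The functions $f(-ir;q\xi)$ and $f(ir;q^{-1}\xi)$ solve the same equation, and their Wronskian, evaluated at infinity, does not depend on $\xi$. For $p\ne0$, the function $f$ is a multiple of $B_p\varphi_{-p}-B_{-p}\varphi_p$ by a factor that does not depend on $\xi$. So the same Wronskian, evaluated at $r=0$, is a fixed multiple of the left side of \eqref{QW} for $B$. Setting $\xi=0$ identifies the constant.

\medskip\noindent\emph{Step 3: bounds in $p$.}
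By \eqref{Cauchy}, $a_k$ is holomorphic for $\Re p>-g$ and $|a_k(p)|\le C_k'\,a_1(\Re p)^k$ for a constant $C_k'$. Here $a_1(p)=O(p^{2g-1})$ as $p\to+\infty$. We claim that $b_k$ obeys a bound of the same form for $\Re p\ge0$.

Let $I_p$ and $K_p$ be the modified Bessel functions. Variation of constants gives
\[
\varphi_p(r)=I_p(r)+\xi\int_0^r\big(I_p(r)K_p(r')-K_p(r)I_p(r')\big)\varphi_p(r')\,r'^{\,2g-1}dr',
\]
and $B_p=\lim_{r\to\infty}\varphi_p/I_p$. Iterating, we obtain the Fredholm series
\[
b_k(p)=\frac1{k!}\int_{\R_+^k}\det\big[I_p(r_i\wedge r_j)K_p(r_i\vee r_j)\big]\prod_jr_j^{2g-1}dr_j .
\]
For $r\le r'$ there is the classical formula \cite[p.~140]{Leb}
\[
I_p(r)K_p(r')=\frac12\int_{\log(r'/r)}^\infty e^{-pt}J_0\Big(\sqrt{2rr'\cosh t-r^2-r'^2}\Big)\,dt .
\]
With $t=\log(r'/r)+\tau$, the argument of $J_0$ is at least $2r'\sinh(\tau/2)$. Also $|J_0(x)|\le1\wedge x^{-1/2}$. So every entry in row $i$ of the determinant is bounded by
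\[
\frac12\int_0^\infty e^{-\tau\Re p}\,\big(1\wedge(2r_i\sinh(\tau/2))^{-1/2}\big)\,d\tau .
\]
Since $g<1/4$, the integral of this against $r_i^{2g-1}dr_i$ is a constant times $a_1(\Re p)$. This proves the claim. The same formula, together with $\int_0^\infty r^{2g-1}J_0(r)\,dr=2^{2g-1}\Gamma(g)/\Gamma(1-g)$, gives $a_1=c_1b_1$.

\medskip\noindent\emph{Step 4: uniqueness.}
Let $2\le k\le n$, and suppose that $a_j=c_1^jb_j$ for $j<k$. Put $\delta=a_k-c_1^kb_k$. Comparing the coefficients of $\xi^k$ in the two versions of \eqref{QW} shows that $\sin(\pi(kg+p))\,\delta(p)$ is even on $i\R$. By the reflection formula for $\Gamma$, so is
\[
\delta(p)\,\frac{\Gamma(1-kg+p)}{\Gamma(kg+p)} .
\]
This function is holomorphic in the right half-plane and continuous up to its boundary. It therefore extends to an even entire function. By Step 3 it is $O(|p|^{1-2kg})$, so it is constant. Along the positive axis it is $O(p^{1-k})$, so it is zero.
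\end{proof}

\section{The Law of the Magnetization}\label{FinalSec}

\subsection{Proof of the Main Theorem}

We return to $p=1-g$. For $1/2<g<3/4$ we combine \eqref{CF}, \eqref{dictionary} and Proposition \ref{integral}. Since $\sigma=d^{-d}c_0c_1$, they give
\begin{equation}\label{series}
\sum_{n\ge0}\frac{t^n}{n!}\int_{[0,2\pi]^n}C_n(\theta)\,d\theta=Z(t\lambda_+,t\lambda_-).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}, part two]
For $\kappa>16/3$ each $C_n$ is integrable. Taking $\lambda_+>|\lambda_-|$ shows that every $\mathcal C_\pi$ is a finite measure. Diagonals carry no mass, because the $\mu_\ell$ have no atoms. In particular $\EE\sum X_\ell^2<\infty$, and so the series defining $\mathcal M$ converges almost surely.

By dominated convergence, the $n$th moment of the truncated sum tends to $\int C_n$. Since this holds for every $n$, we have $\EE[\mathcal M^n]=\int C_n$. The right side of \eqref{series} is entire. So $\mathcal M$ has all exponential moments, and \eqref{series} is its Laplace transform.
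\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part three]
By \eqref{series} the identity holds for $1/2<g<3/4$. We show that both sides are holomorphic near the interval $1/2<g<1-1/(2n)$, which is the range $n>1/d$. For the right side this follows from \eqref{poles}. Indeed, the pole at $d=1/k$, and our convention at that point, affect only the $k$th coefficient of $\log Z$.

For the left side, let $g$ be complex with $\beta'=2\Re g-1\in(0,1-1/n)$. The formula $C_k=\br{\D^k}_0$ of Lemma \ref{swallow} holds in every half-plane coordinate. It extends to all spin values and to complex $g$ by analyticity. Send the midpoint of the largest gap to infinity. The points $x_j$ then lie in a fixed bounded interval, on which the change of coordinates has bounded distortion.

Put the two lines of the $j$th dipole at one third of the distance from $x_j$ to its nearest neighbor. The variable $w_j$ then has a weight of modulus at most $C|w_j-x_j|^{-\beta'-1}$. Two dipoles interact through the factor $(1-u_{ij}u_{ji})^{2g}$, where
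\[
u_{ij}=\frac{w_i-x_i}{w_i-x_j},\qquad|u_{ij}|<1 .
\]
By Mayer's expansion, $C_n^T$ is obtained by replacing the product of these factors with a sum over the connected graphs on $\{1,\dots,n\}$. An edge has weight $(1-u_{ij}u_{ji})^{2g}-1=O(|u_{ij}u_{ji}|)$.

In each graph choose a spanning tree, and root it at an endpoint of its longest edge $e_0$. For each vertex $i$ keep only one factor $|u_{ij}|$. Here $j$ is the parent of $i$, or the other endpoint of $e_0$ if $i$ is the root. We have
\[
\int|w_i-x_i|^{-\beta'}|w_i-x_j|^{-1}\,|dw_i|\le C|x_i-x_j|^{-\beta'} .
\]
It follows that, locally uniformly in $g$,
\[
|C_n^T(x)|\le C\sum_{\text{trees}}|e_0|^{-\beta'}\prod_e|e|^{-\beta'} .
\]
Use the $n-1$ edge lengths as integration variables. Integrating out the shorter edges leaves $\int_0^C|e_0|^{\,n-2-n\beta'}d|e_0|$, which is finite because $\beta'<1-1/n$. Hence $\int C_n^T$ converges absolutely and is holomorphic in $g$.
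\end{proof}

\begin{remark}
Let $\kappa=16/3$ and let the spins be $\pm1$. Then $\sigma=4\sqrt\pi$ and $E_-=-E_+$. The functions $\psi_E(x)$ and $\psi_{-E}(-x)$ solve the same harmonic oscillator equation, and $Z$ is a multiple of their Wronskian. This gives $Z(t,-t)=\sqrt\pi\,e^{ct^2}/\Gamma(\frac12+4\pi t^2)$ for a constant $c$, which is the form of the free fermion answer \cite{Cha}.
\end{remark}

\subsection{Percolation}

\begin{proof}[Proof of Corollary \ref{perc}]
Here $q=e^{2\pi i/3}$, and $\psi_E(x)$ is a fixed multiple of $\Ai(x+E)$. Recall that $\Ai(0)\Ai'(0)=-1/(2\sqrt3\,\pi)$.

For spins $\pm1$ we have $E_\pm=\pm i\sqrt3\,\sigma$. So $\mathcal M/(\sqrt3\,\sigma)$ has characteristic function
\[
-\sqrt3\,\pi\big(\Ai(k)\Ai'(-k)+\Ai'(k)\Ai(-k)\big).
\]
Insert $\Ai(k)=\frac1{2\pi}\int_{\R+i}e^{i(s^3/3+ks)}ds$ twice, and change variables to $x=s-s'$ and $w=s+s'$. The expression in parentheses becomes
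\[
\frac1{8\pi^2}\int_\R e^{ikx}\int_{\R+2i}iw\,e^{i(w^3/12+wx^2/4)}\,dw\,dx
=\frac{4^{2/3}}{4\pi}\int_\R e^{ikx}\Ai'(4^{-2/3}x^2)\,dx .
\]
This proves the first statement.

For the second, note that $\mm_k=-\lambda_-+O(\lambda_-^2)$ when $\lambda_+=1$ and $k\ge2$. Hence
\[
\sum_{n\ge2}\frac{\lambda^n}{n!}\,\EE\sum_\ell(X_\ell/\sigma)^n=-\frac\lambda\sigma\,\frac{\partial Z}{\partial\lambda_-}(\lambda/\sigma,0).
\]
Let $P(\lambda)=\Ai(q\lambda)\Ai(q^{-1}\lambda)$. Differentiating \eqref{Zdef} and using Airy's equation, we find that the right side equals
\[
\sqrt3\,\pi\,\big(P'-\lambda P''+4\lambda^2P\big)+\text{constant}.
\]
By \cite[9.2.11 and 9.11.4]{DLMF}, $P(\lambda)=\frac14\pi^{-3/2}\int_0^\infty t^{-1/2}e^{\lambda t-t^3/12}dt$. The numbers $s_k=\int_0^\infty t^{k-1/2}e^{-t^3/12}dt$ satisfy $s_{k+3}=(4k+2)s_k$. So for $n\ge2$,
\[
\EE\sum_\ell(X_\ell/\sigma)^n=\frac{3\sqrt3}{2\sqrt\pi}\,(n-1)\,s_{n-2}=\frac{3\sqrt3}{4\sqrt\pi}\Big(s_{n-2}+\frac{s_{n+1}}2\Big).
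\]
These are the moments of the stated measure. They determine it, since $t^2$ times that measure is finite and has exponential moments.
\end{proof}

\subsection{Strong Fields}

\begin{proof}[Proof of Corollary \ref{strong}]
Let $V(x)=x^{m-2}(x+E)$ with $|\arg E|<\pi$. By the analytically continued beta integral, $\int_0^x\sqrt V$ exceeds the series in the definition of $\psi_E$ by $cE^{1/d}$, where $c=\Gamma(m/2)\Gamma(-1/d)/\Gamma(-1/2)$. Hence $\psi_E=e^{cE^{1/d}}\tilde\psi_E$, where $\tilde\psi_E\sim V^{-1/4}\exp(-\int_0^x\sqrt V)$.

Let $|E|\to\infty$ with $\arg E$ fixed. In the variable $s=|E|^{1/m}x$ the potential becomes $s^{m-2}(e^{i\arg E}+\epsilon s)$, with $\epsilon\to0$. The Liouville--Green error on $[s,\infty)$ is $O(s^{-m/2})$, uniformly in $\epsilon$. So we may pass to the limit $\epsilon=0$, and we get
\[
\tilde\psi_E(0)\sim E^{-1/(2m)}k(0),\qquad\tilde\psi_E'(0)\sim E^{1/(2m)}k'(0),
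\]
where $k(s)=2\sqrt{s/\pi m}\,K_{1/m}(2s^{m/2}/m)$. The expansion of $K_{1/m}$ at zero gives $k(0)k'(0)=-1/\sin(\pi/m)$. The same computation with $m+1$ in place of $m$ gives $\psi_0(0)\psi_0'(0)=-1/\sin\pi g$. Substituting into \eqref{Zdef}, with $E_\pm=|E_+|e^{\pm i\phi}$ and $1+1/m=1/g$, gives the asymptotic formula.

Finally, suppose that $\PP(y_\ell=\lambda_+)=1/Q$, where $Q=[2]^2$. Then $E_+$ is a positive multiple of $(Q-1)q-q^{-1}=[2]q^2$, so $\phi=\pi(2g-1)$. The prefactor becomes $-1/(2\cos\pi g)=Q^{-1/2}$.
\end{proof}

\end{document}
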